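\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbb M}
\newcommand{\V}{\mathcal V}
\newcommand{\E}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\Q}{\mathcal Q}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Cubic NLS on $\R^2\times\T$ at almost critical regularity]{Global well-posedness for the defocusing cubic nonlinear Schr\"odinger equation on $\R^2\times\T$ at almost critical regularity}
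\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This article concerns large solutions of infinite energy to the defocusing cubic nonlinear Schr\"odinger equation on the waveguide $\R^2\times\T$. We prove global well-posedness in $H^s$ for every $s>\frac12$, which is the whole range above the scaling exponent. The result was known for $s>\frac56$. We compare the high frequencies with the linear flow generated by the potential of the infinite dimensional resonant system, and we prove a long time Strichartz estimate and a frequency localized interaction Morawetz estimate for this flow.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We consider the Cauchy problem for the defocusing cubic nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
\begin{cases}
i\partial_tu+\Delta u=|u|^2u,\\
u(0)=u_0\in H^s(\M),
\end{cases}
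\end{equation}
on the waveguide $\M=\R^2_x\times\T_y$, where $\T=\R/2\pi\Z$. Smooth solutions conserve the mass $\|u\|_2^2$ and the energy
$$E(u)=\int_\M\tfrac12|\nabla u|^2+\tfrac14|u|^4 .$$
At small scales the equation is three dimensional, and its critical regularity is $s=\frac12$. At large scales it is two dimensional and mass-critical, and the Fourier modes in $y$ follow the resonant system
\begin{equation}\label{res}
i\partial_tu_k+\Delta_xu_k=\Big(2\sum_{j\in\Z}|u_j|^2-|u_k|^2\Big)u_k,\qquad k\in\Z .
\end{equation}

A basic question about waveguides is how much of the Euclidean large data theory survives when some directions are compact. Tzvetkov and Visciglia \cite{TV} treated small data on product spaces, and Hani and Pausader \cite{HP} introduced resonant systems into the large data problem. Yang and Zhao \cite{YZ} proved scattering for \eqref{res} in $L^2_xh^1$ by extending the method of Dodson \cite{D}. With this input, Cheng, Guo, Yang and Zhao \cite{CGYZ} proved that all $H^1$ solutions of \eqref{nls} scatter. So \eqref{nls} is well understood in the energy space, half a derivative above its critical regularity.

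On $\R^3$ this half derivative has a long history. Bourgain \cite{B} obtained global solutions for $s>\frac{11}{13}$. The $I$-method of Colliander, Keel, Staffilani, Takaoka and Tao gave $s>\frac56$ and then $s>\frac45$ \cite{I1,I2}; see \cite{Su} for later improvements. Dodson \cite{D2} reached $s>\frac12$ for radial data. Very recently Su and Zhao \cite{SZ} proved global well-posedness and scattering on $\R^3$ for all $s>\frac12$ without symmetry; see also \cite{MMSZ}. On $\M$, the best threshold known to us is $s>\frac56$, due to Zhao and Zheng \cite{ZZ}; see also \cite{DFYZZ}.

We close the gap on the waveguide, up to the endpoint. Our main theorem is the following.

\begin{theorem}\label{main}
Let $\frac12<s<1$. For every $u_0\in H^s(\M)$, problem \eqref{nls} has a unique global solution $u\in C(\R;H^s)\cap L^2_{\rm loc}(\R;L^\infty)$. It depends continuously on $u_0$, and
$$\|u(t)\|_{H^s}\le C\big(s,\|u_0\|_{H^s}\big)\,(1+|t|)^{\frac{16(1-s)}{2s-1}} .$$
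\end{theorem}

\begin{remark}
For $s\ge1$, global existence follows from energy conservation. Thus \eqref{nls} is globally well-posed for all $s>\frac12$. Below $\frac12$ the three dimensional cubic equation is ill-posed, by a mechanism which is local in space \cite{CCT}. Taking data odd or even in $y$ gives Theorem \ref{main} on the slab $\R^2\times(0,\pi)$ with Dirichlet or Neumann conditions. We do not treat the endpoint $s=\frac12$, and we do not prove scattering below $H^1$.
\end{remark}

The proof has two ingredients. To state them, put $\ga=(2s-1)/8$ and, for a dyadic number $N$,
$$\mathcal H_N(f)=\|f\|_2+N^{2s-2}E(P_{\le N}f)+\Big(\sum_{\La>N}\La^{2s}\|P_\La f\|_2^2\Big)^{1/2}.$$
Given a solution $u$, let $U(t)$ be the unitary propagator of the linear equation
\begin{equation}\label{flow}
i\partial_tw+\Delta w=\V w,\qquad \V(t,x)=\frac1\pi\int_\T|u(t,x,y)|^2\,dy .
\end{equation}
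In Fourier modes, $\V$ is the potential $2\sum_j|u_j|^2$ of \eqref{res}. In the next two theorems $u\in C(I;H^\infty)$ solves \eqref{nls} on $I=[0,T]$, $T\le1$, and
\begin{equation}\label{H}
\sup_{t\in I}\mathcal H_N(u(t))\le R,\qquad N\ge N_0(s,R).
\end{equation}

\begin{theorem}[Long time Strichartz estimate]\label{lts}
Assume \eqref{H}. For all dyadic $\La\ge N$ and all $\epsilon>0$,
$$\|P_\La u\|_{L^2_tL^\infty(I\times\M)}\lesssim_\epsilon\La^{\frac12-s+\epsilon},\qquad
\sup_{t\in I}\|P_\La u(t)-U(t)P_\La u(0)\|_2\lesssim\La^{-s-\ga/2}.$$
\end{theorem}

\begin{theorem}[Energy increment]\label{inc}
Assume \eqref{H}. For all $t\in I$,
$$|E(P_{\le N}u(t))-E(P_{\le N}u(0))|\lesssim N^{2-2s-\ga/2}.$$
\end{theorem}

The constants depend on $s$ and $R$ but not on $N$. The interval $I$ is long in the sense that the local theory only covers times of order $N^{-C}$.

On $\R^3$ a wave of high frequency crosses the rest of the solution once and leaves. On $\M$ it may travel around the circle and never leave. This causes the main difficulty. For such a wave $\V$ is not a perturbation, and we can bound $\|\V\|_{L^2_{t,x}}$ only by a power of $N$. We therefore keep $\V$ in the linear flow, and prove an interaction Morawetz estimate between $u$ and an arbitrary solution of \eqref{flow} (Theorem \ref{second}). The nonresonant interactions are then removed by an integration by parts in time. The sextic terms which this produces are controlled by the potential energy term of the same Morawetz estimate.

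A second difficulty is that the low frequencies of $u$ are large in the critical norm, so they obey no useful Strichartz estimate. Against waves which move fast in $x$ we use instead their H\"older continuity in time, together with an exact virial identity (Lemma \ref{free}).

Several of our tools are taken from earlier work. The truncated energy is that of the $I$-method \cite{I1}. The bilinear virial identity is due to Planchon and Vega \cite{PV}; see also \cite{CGT}. Its use in long time Strichartz estimates, and the induction on frequency, come from \cite{D}, and in vector-valued form from \cite{YZ}. The decomposition into slabs is from \cite{HTT}, the function spaces are from \cite{KT,HHK}, and the integration by parts in time is the normal form method \cite{Sh}. No earlier global result for \eqref{nls} or \eqref{res} is used.

Section 2 contains the local theory and the first consequences of \eqref{H}. Section 3 records the interaction Morawetz estimate and introduces the function spaces. In Section 4 we state three bilinear estimates and deduce Theorem \ref{lts} from them. They are proved in Section 5. Section 6 proves Theorem \ref{inc} and Theorem \ref{main}.

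\medskip
{\bf Notation and Preliminaries.}
We write $z=(x,y)$, $\zeta=(\xi,k)\in\R^2\times\Z$, $F(u)=|u|^2u$, $\cL=i\partial_t+\Delta$ and $|f|_y=\|f\|_{L^2_y}$. A \emph{free wave} is a solution of $\cL g=0$. Space-time norms are taken over $I$ unless we say otherwise.

Fix a smooth radial $\phi$ with $0\le\phi\le1$, equal to $1$ on the unit ball and supported in the ball of radius $2$. The operators $P^x_{\le\nu}$ and $P^y_{\le\nu}$ have symbols $\phi(\xi/\nu)$ and $\phi(k/\nu)$. We put
$$P_{\le\La}=P^x_{\le\La}P^y_{\le\La},\qquad P_{>\La}=1-P_{\le\La},\qquad P_\La=P_{\le\La}-P_{\le\La/2}\ (\La\ge2),\qquad P_1=P_{\le1},$$
and define $P^x_{>\nu}$ and $P^x_\nu$ likewise. The \emph{frequency} of a function refers to the values of $\max(|\xi|,|k|)$ on its Fourier support, and its \emph{$x$-frequency} to the values of $|\xi|$.

An \emph{average} of $f$ is the convolution of $f$ with a complex measure on $\M$ of total variation $O(1)$. Translates of $f$, and its images under the projections above, are averages of $f$.

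\section{Local wellposedness and a priori bounds}

\begin{lemma}[Strichartz estimate]\label{str}
Let $\eta,\lambda\ge1$, and suppose that $\xi$ lies in a disc of radius $\eta$ on the support of $\hat f$. Then, on any time interval of length one,
\begin{equation}\label{s1}
\|e^{it\Delta}f\|_{L^2_tL^\infty_xL^2_y}^2\lesssim\log(2+\eta)\|f\|_2^2 .
\end{equation}
If in addition $k$ lies in an interval of length $\lambda$, then
\begin{equation}\label{s2}
\|e^{it\Delta}f\|_{L^2_tL^\infty}^2\lesssim(\eta+\lambda^{1/2})\log^2(2+\eta\lambda)\|f\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
By Galilean invariance the disc is centered at $0$. The kernel of $e^{it\Delta_x}P^x_{\le\eta}$ is $O(\min(\eta^2,|t|^{-1}))$, and $e^{it\partial_y^2}$ is unitary. So \eqref{s1} follows from $TT^*$ and Young's inequality.

Let $W_\lambda(t)=\sup_{y,k_0}|\sum_k\phi(\frac{k-k_0}\lambda)e^{i(ky-tk^2)}|$. Squaring the sum and summing by parts gives
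$$W_\lambda(t)^2\lesssim\lambda+\sum_{1\le h\le4\lambda}\min(\lambda,|\sin ht|^{-1}).$$
Over $|t|\le\theta$, the term with index $h$ has integral $O((\theta+h^{-1})\log(2+\lambda))$. By Cauchy--Schwarz,
\begin{equation}\label{weyl}
\int_{|t|\le\theta}W_\lambda(t)\,dt\lesssim(\theta^{1/2}+\theta\lambda^{1/2})\log(2+\lambda).
\end{equation}
Summing over dyadic $\theta\in[\eta^{-2},1]$ bounds $\int_{-1}^1\min(\eta^2,|t|^{-1})W_\lambda\,dt$ by the constant in \eqref{s2}. We conclude by $TT^*$ again.
\end{proof}

\begin{proposition}[Local wellposedness]\label{lwp}
Let $s>\frac12$. Problem \eqref{nls} has a unique solution in $C_tH^s\cap L^2_tL^\infty$ on a time interval of length $c(1+\|u_0\|_{H^s})^{-C}$, with norm $O(\|u_0\|_{H^s})$. It depends continuously on $u_0$, and higher regularity persists.
\end{proposition}

\begin{proof}
Interpolating \eqref{s2} with Bernstein's inequality gives $\|e^{it\Delta}f\|_{L^q_tL^\infty}\lesssim\|f\|_{H^s}$ for some $q>2$. We also have $\|F(u)\|_{H^\sigma}\lesssim\|u\|_\infty^2\|u\|_{H^\sigma}$ for $\sigma\ge0$, and the corresponding bound for differences. So the Duhamel map is a contraction in $C_tH^s\cap L^q_tL^\infty$ for the stated time. Uniqueness and persistence follow from Gronwall's inequality.
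\end{proof}

From now until the proof of Theorem \ref{main} we assume \eqref{H}. The letter $\La$ denotes a dyadic number with $\La\gtrsim N$. We attach to it the parameters
\begin{equation}\label{par}
\E=\La^{2-2s}=\La^{1-8\ga},\qquad\mu_1=\La^{\frac12-3\ga},\qquad\nu_1=\La^{\frac12-2\ga},\qquad\nu_2=\La^{\frac12-\ga},\qquad K=2/\ga .
\end{equation}
The thresholds $\mu_1,\nu_1,\nu_2$ are rounded to powers of $2$. They satisfy $\E^{1/2}\ll\mu_1\ll\nu_1\ll\nu_2\ll\La^{1/2}$.

We write $A\lessapprox B$ if $A\le C_\epsilon\La^\epsilon B$ for every $\epsilon>0$. A hypothesis such as $\La\gtrsim N$, or ``$x$-frequency $\gtrsim\nu_1$'', allows any fixed constant, on which the conclusion may depend. We take $N$ large in terms of the finitely many constants that occur.

By \eqref{H} and Bernstein's inequality, for $t\in I$,
\begin{equation}\label{ap}
\|P_{\le\La}u\|_{H^1}^2+\|P_{\le\La}u\|_4^4\lesssim\E,\qquad\|P_{>\La}u\|_2\lesssim\La^{-s},\qquad\|P_{>\La}u\|_3\lesssim\La^{\frac12-s}.
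\end{equation}
In particular $\|P^x_{>\mu}u\|_2\lesssim\E^{1/2}/\mu$ for $\mu\le\La$. Since $\|u\|_{H^s}\lesssim N$, Proposition \ref{lwp} gives the crude bounds
\begin{equation}\label{crude}
\|u\|_{L^2_tL^\infty}+\|u\|_{L^4_{t,z}}\lesssim N^C .
\end{equation}
We extend $u$ to all times by the free evolution outside $I$, so that $\cL u=1_IF(u)$. The $L^2$ based bounds above then hold on $\R$.

\begin{lemma}\label{holder}
For all $t,t'\in\R$ we have $\|P_{\le\La}u(t)-P_{\le\La}u(t')\|_2^2\lesssim\E|t-t'|$.
\end{lemma}

\begin{proof}
On each component of $\R\setminus I$ this follows from the $H^1$ bound, so let $t,t'\in I$. Put $\tilde u=P_{\le\La}u$ and $g=\tilde u(t)-\tilde u(t')$. Then $\|g\|_{H^1}^2+\|g\|_4^4\lesssim\E$ and $\|g\|_\infty^2\lesssim\La\E$. At any time in $I$,
$$|\langle\partial_t\tilde u,g\rangle|\lesssim\|\nabla\tilde u\|_2\|\nabla g\|_2+\|\tilde u\|_4^3\|g\|_4+\|P_{>\La}u\|_3^3\|g\|_\infty\lesssim\E+\La^{-12\ga}(\La\E)^{1/2}\lesssim\E .$$
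Integrate from $t'$ to $t$.
\end{proof}

\section{Interaction Morawetz estimate and $V^2$ spaces}

Fix a unit vector $\omega\in\R^2$ and put $r=x\cdot\omega$. We regard a function $f$ on $\M$ as a function of $r$ with values in $\mathfrak H=L^2(\omega^\perp\times\T)$, and put
$$n_f(r)=\|f(r)\|_{\mathfrak H}^2,\qquad j_f(r)=2\im\langle\partial_rf,f\rangle_{\mathfrak H}.$$
If $\cL f=H$, then
\begin{equation}\label{cons}
\begin{aligned}
\partial_tn_f+\partial_rj_f&=2\im\langle H,f\rangle_{\mathfrak H},\\
\partial_tj_f+\partial_r\big(4\|\partial_rf\|_{\mathfrak H}^2-\partial_r^2n_f\big)&=2\re\big(\langle H,\partial_rf\rangle_{\mathfrak H}-\langle\partial_rH,f\rangle_{\mathfrak H}\big).
\end{aligned}
\end{equation}
For $H=F(f)$ the right sides are $0$ and $-\partial_rq_f$, where $q_f(r)=\int_{\omega^\perp\times\T}|f|^4$. Define
$$M(f,g)=\iint\sgn(r-r')\big(j_f(r)n_g(r')-n_f(r)j_g(r')\big)\,dr\,dr' .$$
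Expanding the square shows that
\begin{equation}\label{square}
4\|\partial_r(f\otimes\bar g)\|_{\mathfrak H\otimes\mathfrak H}^2=4\|\partial_rf\|_{\mathfrak H}^2n_g+4n_f\|\partial_rg\|_{\mathfrak H}^2+2\,\partial_rn_f\,\partial_rn_g-2j_fj_g .
\end{equation}
Hence \eqref{cons} gives the identity of Planchon and Vega \cite{PV}:
\begin{equation}\label{pv}
\frac d{dt}M(f,g)=8\int\|\partial_r(f\otimes\bar g)\|^2\,dr+(\text{contributions of $\cL f$ and $\cL g$}).
\end{equation}
If $\cL f=F(f)$, the contribution of $\cL f$ is $2\int q_fn_g\,dr\ge0$. We write $D_\omega(f,g)$ for the integral of $\|\partial_r(f\otimes\bar g)\|^2$ in $t$ and $r$.

By \eqref{square} and Cauchy--Schwarz, $\|\partial_r(f\otimes\bar f)\|^2\ge(\partial_rn_f)^2$. The Fourier transform of $n_f$ is the restriction of that of $|f|_y^2$ to the line $\R\omega$. Integrating in $\omega$, we obtain
\begin{equation}\label{radon}
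\big\||f|_y^2\big\|_{L^2_tH^{1/2}_x}^2\lesssim\|f\|_{L^\infty_tL^2}^4+\sup_\omega D_\omega(f,f).
\end{equation}

To bound $M$, put $\|f\|_B=\sum_{\alpha\ge1}\alpha^{1/2}\|P^x_\alpha f\|_2$. Then
\begin{equation}\label{mom}
\Big|\int a(r)j_f(r)\,dr\Big|\lesssim(\|a\|_\infty+\|a'\|_1)\|f\|_B^2 .
\end{equation}
Indeed, in each pair of dyadic pieces of $f$ we move the derivative to the piece of lower frequency. For the term containing $a'$ we use $\|P^x_\alpha f\|_{L^\infty_r\mathfrak H}\lesssim\alpha^{1/2}\|P^x_\alpha f\|_2$. It follows that $|M(f,g)|\lesssim\|f\|_B^2\|g\|_2^2+\|f\|_2^2\|g\|_B^2$. Also, \eqref{ap} gives $\|u\|_B^2\lesssim\E^{1/2}$.

\begin{lemma}[Interaction Morawetz estimate]\label{mor}
We have
\begin{equation}\label{V}
\|\V\|_{L^2_tH^{1/2}_x}^2\lesssim\E^{1/2},\qquad\|\V\|_{L^2_{t,x}}^2\lesssim\La^{1/3}.
\end{equation}
Next, let $f$ be the convolution of $u$ with a measure on $\R\times\M$ of total variation $O(1)$, and suppose that $f$ has $x$-frequency $\lesssim\mu$. Let $g$ be a free wave with $|\xi|\sim|\xi\cdot\omega|\sim\eta$ on its Fourier support, where $\eta\gg\mu$ and $\eta\gtrsim\E^{1/2}$. Then
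\begin{equation}\label{plane}
\int_\R\int_\R n_fn_g\,dr\,dt\lesssim\eta^{-1}\|g(0)\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{pv}, $D_\omega(u,u)\lesssim\E^{1/2}$. With \eqref{radon} this is the first bound in \eqref{V}. The second follows from $\|\V\|_2\lesssim\|\V\|_1^{1/3}\|\V\|_{H^{1/2}}^{2/3}$ and $|I|\le1$.

By \eqref{pv} on the whole line, $D_\omega(u,g)\lesssim\eta\|g(0)\|_2^2$. The same bound holds for each space-time translate of $u$, and hence for $f$ by Minkowski's inequality. Since $f\otimes\bar g$ has frequency $\sim\eta$ in $r$, we obtain \eqref{plane}.
\end{proof}

\begin{definition}
Let $S(t)$ be $e^{it\Delta}$ or $U(t)$. For a right continuous $w:I\to L^2(\M)$, put
$$\|w\|_{V_S}^2=\sup_t\|w(t)\|_2^2+\sup_{t_0<t_1<\cdots}\sum_j\|S(t_{j+1})^{-1}w(t_{j+1})-S(t_j)^{-1}w(t_j)\|_2^2 .$$
We call the two spaces $V_\Delta$ and $V_U$. An \emph{atom} is a function $\sum_j1_{I_j}(t)S(t)w_j$ with disjoint intervals $I_j$ and $\sum\|w_j\|_2^2\le1$. Atoms have norm $O(1)$. A \emph{wave of size $c$} is an average of a function $w$ with $\|w\|_{V_U}\le c$.
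\end{definition}

The first three of the following properties are standard \cite{KT,HHK}.

\begin{proposition}\label{vs}
\begin{enumerate}
\item If $w(t)=\int_0^tS(t)S(t')^{-1}G(t')\,dt'$, then $\|w\|_{V_S}\lesssim\sup|\int_I\langle G,\varphi\rangle dt|$, where the supremum is over atoms $\varphi$.
\item Let $\|w\|_Z$ be the $L^2(I)$ norm of a time dependent seminorm of $w(t)$, with $\|w\|_Z\le\La^C\|w\|_{L^\infty_tL^2}$. If $\|S(t)w_0\|_Z\le A\|w_0\|_2$ for all $w_0$, and $A\ge\La^{-C}$, then $\|w\|_Z\lessapprox A\|w\|_{V_S}$.
\item If $\|w\|_{V_U}\le1$ and $\lambda\ge1$, there is $w^\lambda$ with $\|w^\lambda\|_{V_U}\lesssim1$ and
$$\|w-w^\lambda\|_{L^2_{t,z}}\lesssim\lambda^{-1/2},\qquad\|(\cL-\V)w^\lambda\|_{L^2_{t,z}}\lesssim\lambda^{1/2}.$$
\item $\|U(t)w_0\|_{V_\Delta}^2\lesssim\La^{1/3}\|w_0\|_2^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Compute the $\ell^2$ norm of the increments by duality.

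(2) Let $\|w\|_{V_S}\le1$. Stop each time $S^{-1}w$ has moved by $2^{-n}$. This gives a piecewise solution $w_n$ with $O(4^n)$ pieces and $\|w-w_n\|_{L^\infty L^2}\le2^{-n}$. Each $w_{n+1}-w_n$ is a bounded multiple of an atom, so its $Z$ norm is $O(A)$. Sum over $n\lesssim\log\La$ and use the crude bound for the remainder.

(3) Extend $\tilde w=U^{-1}w$ by constants outside $I$. Then $\|\tilde w(\cdot+h)-\tilde w\|_{L^2_{t,z}}^2\lesssim|h|$. Mollify $\tilde w$ in time at scale $\lambda^{-1}$.

(4) By \eqref{V} we can cut $I$ into $O(\La^{1/3})$ intervals on which $\|\V\|_{L^2_{t,x}}$ is small. On each of them, the $L^4_{t,x}L^2_y$ Strichartz estimate of $\R^2$ and (1) bound the $V_\Delta$ norm by $C\|w_0\|_2$. The squares of these norms add, up to a constant.
\end{proof}

We refer to (2) as \emph{transference}.

\section{Long time Strichartz estimate}

We first state the estimates on which this section rests. Their proofs are given in Section 5. In the next four statements, $v$ is a wave of size one and $f$ is an average of $u$.

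\begin{proposition}\label{waves}
We have
\begin{align}
\|v\|_{L^2_tL^\infty_xL^2_y}&\lessapprox\La^{1/6}&&\text{if $v$ has $x$-frequency $\lesssim\La^K$,}\label{w1}\\
\|v\|_{L^2_tL^\infty}&\lessapprox\La^{1/2}&&\text{if $v$ has frequency $\lesssim\La$.}\label{w2}
\end{align}
\end{proposition}

\begin{theorem}[First bilinear Strichartz estimate]\label{first}
Suppose that $v$ has $x$-frequency $\gtrsim\nu_1$ and $\lesssim\La^K$. Then
\begin{equation}\label{b1}
\|v\|_{L^2_tL^\infty_xL^2_y}\lessapprox1,\qquad\big\||f|_y|v|_y\big\|_{L^2_{t,x}}\lessapprox\La^{-\ga/2}.
\end{equation}
If in addition $v$ has frequency $\gtrsim\La$ and $\lesssim\La^K$, and $f$ has frequency $\lesssim\La$, then
\begin{equation}\label{b2}
\|fv\|_{L^2_{t,z}}\lessapprox\La^{-\ga/2}.
\end{equation}
\end{theorem}

The second estimate is the frequency localized interaction Morawetz estimate for the flow \eqref{flow}.

\begin{theorem}[Second bilinear Strichartz estimate]\label{second}
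Let $\nu_1\lesssim\nu\lesssim\nu_2$, and suppose that $v$ has $x$-frequency $\lesssim\nu$. Then
\begin{equation}\label{b3}
\int_I\int_{\R^2}|v|_y^2\Big(\int_\T|f|^4dy\Big)dx\,dt\lessapprox\nu^2 .
\end{equation}
If $f$ has $x$-frequency $\sim\eta$, where $\nu\ll\eta\lesssim\La$, then
\begin{equation}\label{b4}
\big\||f|_y|v|_y\big\|_{L^2_{t,x}}\lessapprox\nu/\eta .
\end{equation}
\end{theorem}

\begin{theorem}[Third bilinear Strichartz estimate]\label{third}
Suppose that $v$ has $x$-frequency $\lesssim\nu_1$ and frequency between $2^{-4}\La$ and $C\La^K$. Suppose that $f$ has frequency $\le2^{-10}\La$ and $x$-frequency $\sim\eta\gtrsim\nu_2$. Then $\|fv\|_{L^2_{t,z}}\lessapprox\La^{-\ga}$.
\end{theorem}

We also need a quadrilinear estimate for nonresonant interactions. For a symbol $m$, let
$$\Q_m(f_1,f_2,f_3,f_4)=c\int_{\zeta_1-\zeta_2+\zeta_3-\zeta_4=0}m\,\hat f_1(\zeta_1)\overline{\hat f_2(\zeta_2)}\hat f_3(\zeta_3)\overline{\hat f_4(\zeta_4)},$$
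normalized so that $\Q_1=\int_\M f_1\bar f_2f_3\bar f_4$. Put
$$a=k_1-k_2=k_4-k_3,\qquad b=k_3-k_2=k_4-k_1,\qquad\psi_L(a)=\phi(a/L)-\phi(2a/L).$$
The sum of $\psi_L(a)$ over dyadic $L\ge1$ is $1_{a\neq0}$.

\begin{lemma}[Nonresonant interactions]\label{nonres}
Let $\nu_1\lesssim\nu\lesssim\nu_2$ and $m=\psi_{L_1}(a)\psi_{L_2}(b)$ with $L_2\gtrsim\La$. Suppose that $f_1,\dots,f_4$ have $x$-frequency $\le\eta$, where $100\eta^2\le L_1L_2$. Assume one of the following.
\begin{enumerate}
\item $f_1,f_2$ are averages of $u$, and $f_3,f_4$ are waves of size one with $x$-frequency $\lesssim\nu$.
\item $L_1\gtrsim\La$, $f_1,f_3$ are averages of $u$ with frequency $\lesssim\La$, and $f_2,f_4$ are waves of size one with $x$-frequency $\lesssim\nu$.
\end{enumerate}
Then $|\int_I\Q_m(f_1,f_2,f_3,f_4)\,dt|\lessapprox\nu\La^{-1/2}$.
\end{lemma}

Let $[g]$ denote the mean of $g$ over $\T$, and define
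$$\cN(f_1,f_2,f_3)=f_1\bar f_2f_3-[f_1\bar f_2]f_3-[f_3\bar f_2]f_1,\qquad\text{so that}\quad F(u)=\V u+\cN(u,u,u).$$
The form $\langle\cN(f_1,f_2,f_3),f_4\rangle$ has symbol $1-1_{a=0}-1_{b=0}$. It has the same symmetries as $\Q_1$, so any of its entries can be moved to the last place. The terms containing $[\,\cdot\,]$ are averages of $\Q_1$ over translations in $y$ of two of the entries. Hence any bound for $\Q_1$ which is invariant under translations of the entries applies to them too. Finally, put
$$X(\La)=\sup_{\La'\ge2^{-20}\La}(\La')^s\|P_{\La'}u\|_{V_U}.$$

\begin{proposition}\label{quad}
Let $f_1,f_2,f_3$ be averages of $u$, and let $f_4$ be a wave of size one with frequency in $[\La/2,2\La]$. Then
\begin{equation}\label{q1}
\Big|\int_I\langle\cN(f_1,f_2,f_3),f_4\rangle\,dt\Big|\lessapprox\La^{-s-\ga}(1+X(\La)).
\end{equation}
If one of the four functions has $x$-frequency $\gtrsim\nu_2$, the same bound holds for $\int_I\Q_1(f_1,f_2,f_3,f_4)\,dt$.
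\end{proposition}

\begin{proof}
Write $X=X(\La)$. Inputs of frequency above $\La^K$ contribute at most
$$\|P_{>\La^K}u\|_3\|u\|_3^2\|f_4\|_\infty\lesssim\La^{-8}\cdot\La\cdot\La^{3/2},$$
which is negligible. Decompose $f_1,f_2,f_3$ dyadically in frequency, and all four functions dyadically in $x$-frequency. This costs a power of $\log\La$. So we may assume that $f_j$ is an average of $P_{\La_j}u$ for $j\le3$, with $\La_j\lesssim\La^K$. The largest $\La_j$ is at least $\La/8$. If $\La_j\ge2^{-20}\La$, then $f_j$ is a wave of size $\La_j^{-s}X$, and \eqref{ap} and \eqref{w2} at scale $\La_j$ give
\begin{equation}\label{inputs}
\|f_j\|_{L^\infty_tL^2}\lesssim\La^{-s},\qquad\|f_j\|_{L^2_tL^\infty}\lessapprox\La^{\frac12-s}X .
\end{equation}
Cases 1 and 2 below estimate $\Q_1$, and therefore each term of $\cN$. Case 3 is needed only for \eqref{q1}.

\smallskip
\emph{Case 1: all $\La_j\ge2^{-20}\La$.} Place two inputs in $L^\infty_tL^2$, and the third input and $f_4$ in $L^2_tL^\infty$. We obtain $\La^{-2s}\La^{\frac12-s}\La^{\frac12}X=\La^{-s-8\ga}X$.

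\smallskip
In the remaining cases we fix an index $c\le3$ with $\La_c<2^{-20}\La$.

\smallskip
\emph{Case 2: one of the four functions has $x$-frequency $\gtrsim\nu_2$.} Since $\xi_1-\xi_2+\xi_3-\xi_4=0$, at least two of them do. Call these functions fast.

Suppose first that two inputs have $\La_j<2^{-10}\La$. The other input and $f_4$ are waves of frequency at least $2^{-4}\La$. Pair each low input with one of these waves in such a way that each pair contains a fast function. If the wave in a pair has $x$-frequency $\gtrsim\nu_1$, apply \eqref{b2}. Otherwise its partner is fast, and we apply Theorem \ref{third}. Cauchy--Schwarz gives $\La^{-\ga}\La^{-s}X$.

Suppose next that both inputs other than $f_c$ have $\La_j\ge2^{-10}\La$. Then we have three waves, and at least one is fast. Pair it with $f_c$ and apply \eqref{b2}. Of the two remaining waves, place an input in $L^\infty_tL^2$ and the other in $L^2_tL^\infty$. By \eqref{inputs} and \eqref{w2}, the result is $\La^{-\ga/2}\La^{\frac12-2s}X\le\La^{-s-\ga}X$.

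\smallskip
\emph{Case 3: all four $x$-frequencies are $\lesssim\nu_2$.} Now $|k_4|\ge\La/2$, and $|k_j|\ge\La_j/2$ whenever $\La_j\gtrsim\La$. Since $|k_c|\ll|k_4|$, we cannot have $a=b=0$. So the symbol of $\cN$ equals
$$1_{a\ne0}1_{b\ne0}=\sum_{L_1,L_2}\psi_{L_1}(a)\psi_{L_2}(b),$$
and only $O(\log^2\La)$ terms occur. By symmetry, assume $\La_3\ge\La_1$.

If $\La_3\ge2^{-10}\La$, then $f_3$ is a wave and $c\in\{1,2\}$. From $b=k_4-k_1=k_3-k_2$ we get $|b|\gtrsim\La$, and Lemma \ref{nonres}(1) applies. If $\La_3<2^{-10}\La$, then $|a|\sim|b|\sim\La_2\sim\La$, and Lemma \ref{nonres}(2) applies. In both cases we take $\nu\sim\eta\sim\nu_2$, which is allowed because $\nu_2^2\ll\La$. The bound is $\nu_2\La^{-1/2}\La^{-s}X=\La^{-s-\ga}X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lts}]
We have
$$(\cL-\V)P_\La u=P_\La\cN(u,u,u)+[P_\La,\V]u .$$
Test this against an atom $w$ of $V_U$. Proposition \ref{quad} handles the first term. For the commutator, write $\V=\V'+\V''$ with $\V'=P^x_{\le\La/64}\V$.

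Since $\V'$ commutes with $P^y_{\le\La}$, the operator $[P_\La,\V']$ involves only $x$-frequencies $\sim\La$ and $|k|\le2\La$. So we may replace $u$ and $w$ by waves of $x$-frequency $\sim\La$, whose sizes are $O(\La^{-s}X(\La))$ and $O(1)$. Also $|\V'|$ is bounded by an average of $|u|_y^2$. Cauchy--Schwarz and \eqref{b1} give the bound $\La^{-s-\ga}X(\La)$.

In $\langle\V''u,P_\La w\rangle$, one of the two factors of $\V''$ has $x$-frequency $\gtrsim\La$. So the last assertion of Proposition \ref{quad} applies. Finally, by \eqref{V} and \eqref{w1},
$$\Big|\int_I\langle\V''P_\La u,w\rangle\,dt\Big|\le\|\V''\|_{L^2_{t,x}}\|P_\La u\|_{L^2_tL^\infty_xL^2_y}\|w\|_{L^\infty_tL^2}\lessapprox\La^{-\frac14-2\ga}\La^{\frac16-s}X(\La).$$

By Proposition \ref{vs}(1), we have shown that for all $\La\gtrsim N$,
\begin{equation}\label{duh}
\|P_\La u-U(t)P_\La u(0)\|_{V_U}\lessapprox\La^{-s-\ga}(1+X(\La)).
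\end{equation}
Hence $X(\La)\lesssim1+N^{-\ga/2}X(2^{-20}\La)$. On the other hand, \eqref{crude} gives
$$\|P_\La F(u)-\V P_\La u\|_{L^1_tL^2}\lesssim N^C\La^{-s},$$
so $X\lesssim N^C$. After a bounded number of iterations we obtain
\begin{equation}\label{X}
X(\La)\lesssim1\qquad\text{for all }\La\gtrsim N .
\end{equation}
The theorem now follows from \eqref{w2} and \eqref{duh}.
\end{proof}

\section{Proof of the bilinear Strichartz estimates}

We begin with the interaction between the low frequencies of $u$ and a free wave.

\begin{lemma}\label{free}
Let $g$ be a free wave with frequency $\gtrsim\La$ and $\lesssim\La^K$, and with $x$-frequency $\gtrsim\nu_1$. Then
$$\|P_{\le\La}u\cdot g\|_{L^2_{t,z}}^2\lessapprox\La^{-\ga}\|g(0)\|_2^2 .$$
\end{lemma}

\begin{proof}
\emph{Step 1: parabolic decomposition.} Let $\tilde u=P_{\le\La}u$, and let $\Pi_\mu=\phi(D_t/\mu^2)P_{\le\mu}$. By \eqref{ap} and Lemma \ref{holder},
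\begin{equation}\label{parab}
\sup_{t\in\R}\|(1-\Pi_\mu)\tilde u(t)\|_2^2\lesssim\E/\mu^2 .
\end{equation}
Let $\mu_2$ be a small dyadic multiple of $\La$, and write
$$\tilde u=\Pi_{\mu_1}\tilde u+\sum_{\mu_1<\mu\le\mu_2}(\Pi_\mu-\Pi_{\mu/2})\tilde u+(1-\Pi_{\mu_2})\tilde u .$$
For the last term, cut the Fourier support of $g$ into cubes of side $\La$. The products are almost orthogonal. By \eqref{parab} and \eqref{s2}, this term contributes $\lessapprox\E/\La=\La^{-8\ga}$.

Let $f$ be any other term, with parameter $\mu\in[\mu_1,\mu_2]$. It has frequency $O(\mu)$ in space and $O(\mu^2)$ in time. Cut the Fourier support of $g$ into cubes of side $\mu$. Then cut the cube with center $\zeta_0$ into slabs perpendicular to $\zeta_0$, of thickness
$$l=1+\mu^2/\La .$$
Since $|\zeta_0|\gtrsim\La$, the function $|\zeta|^2$ varies by $O(l|\zeta_0|)$ on a slab, and advances by about $2l|\zeta_0|$ from one slab to the next. Take a Schwartz function $\chi(t)\ge1_I(t)$ with compactly supported Fourier transform. The products of $\chi f$ with the pieces of $g$ have boundedly overlapping space-time Fourier supports. So we may assume that $\hat g$ is supported in one slab and $\|g(0)\|_2=1$, provided that we prove the estimate on every unit time interval.

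After a rotation in $x$, we have $\zeta_0=|\zeta_0|(\sin\vartheta,0,\cos\vartheta)$ with $\sin\vartheta\ge0$. Put
$$\eta=|\zeta_0|\sin\vartheta,\qquad\lambda=l+\mu\sin\vartheta\lesssim\mu .$$
On the slab, $k$ ranges over an interval of length $O(\lambda)$. If $\eta>0$, then
\begin{equation}\label{lam}
\lambda\mu/\eta\lesssim l\mu/\eta+\mu^2/\La .
\end{equation}
The densities $n_f,n_g$ below refer to the direction $\omega=e_1$.

\smallskip
\emph{Step 2: $\mu=\mu_1$.} Here $l\sim1$ and $\eta\gtrsim\nu_1\gg\mu$. Bernstein's inequality in $(x_2,y)$ gives $|g|^2\lesssim\mu\lambda\,n_g$. By \eqref{plane} and \eqref{lam},
$$\|fg\|_{L^2_{t,z}}^2\lesssim\mu\lambda/\eta\lesssim\mu_1/\nu_1+\mu_1^2/\La\lesssim\La^{-\ga}.$$

\smallskip
\emph{Step 3: $\mu>\mu_1$, kernel bounds.} Put $m=\E/\mu^2$. Then $\|f\|_{L^\infty_tL^2}^2\lesssim m$, and
\begin{equation}\label{ml}
ml=\E/\mu^2+\E/\La\lesssim\La^{-2\ga}.
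\end{equation}
The slab lies in a box with sides $O(l),O(\mu),O(\mu)$, parallel to $\zeta_0$, $e_2$ and $\zeta_0\times e_2$. We may take the center $\zeta_*$ of the box on the line $\R\zeta_0$. Its first coordinate is $\eta_*=\eta+O(\mu)$. Let $\beta\ge0$ be a product of three one dimensional bumps adapted to this box, with $\beta=1$ on the slab. Let $\Gamma(t,z)$ be the kernel of $e^{it\Delta}\beta(D)$ on $\M$. By $TT^*$ and Schur's test with weight $|f|$,
\begin{equation}\label{schur}
\|fg\|_{L^2_{t,z}}^2\lesssim\sup_{t',z'}\int_{|t|\le1}\int_\M|\Gamma(t,z)|\,|f(t'+t,z'+z)|^2\,dz\,dt .
\end{equation}

We need two bounds for $\Gamma$. First, $\beta(D)$ is an averaging operator, and $\beta$ is supported where $k$ lies in an interval of length $O(\lambda)$. Hence
\begin{equation}\label{k1}
|\Gamma(t,z)|\lesssim|t|^{-1}W_{C\lambda}(t).
\end{equation}

Second, $\Gamma$ is the periodization in $y$ of the corresponding kernel on $\R^3$, which is a product of three one dimensional kernels. By stationary phase, the Euclidean kernel has size $\min(l,|t|^{-1/2})\min(\mu^2,|t|^{-1})$. In the variables $(x_1,y)$ it decays rapidly away from a rectangle centered at $2t\zeta_*$. The sides of this rectangle, along and across $\zeta_0$, have lengths
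$$d_1=l^{-1}+l|t|,\qquad d_2=\mu^{-1}+\mu|t| .$$
Its projection to the $x_1$ axis has length $d=d_1\sin\vartheta+d_2|\cos\vartheta|$. Its chords parallel to the $y$ axis have length at most
$$h=\min\big(2d_1d_2/d,\ d_1|\cos\vartheta|+d_2\sin\vartheta\big)\lesssim\min(d_1d_2/d,\ 1+\lambda|t|).$$
Summing over the periods, we get
\begin{equation}\label{k2}
|\Gamma(t,z)|\lesssim\min(l,|t|^{-1/2})\min(\mu^2,|t|^{-1})(1+h)\Big\langle\frac{x_1-2\eta_*t}d\Big\rangle^{-2}.
\end{equation}

\smallskip
\emph{Step 4: $\mu>\mu_1$, conclusion.} For $|t|\le1/\lambda$ we have $h\lesssim1$. By \eqref{k2}, these times contribute $\lessapprox ml$ to \eqref{schur}.

Now let $\theta\in[1/\lambda,1]$ be dyadic, and let $A_\theta$ be the contribution of $|t|\sim\theta$. By \eqref{k1} and \eqref{weyl},
\begin{equation}\label{A1}
A_\theta\lessapprox m\lambda^{1/2}.
\end{equation}
If $\eta\lesssim\mu$, then $\lambda\lesssim l$ and $A_\theta\lessapprox ml$.

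So let $\eta\gg\mu$. Apply \eqref{plane} to a free wave packet whose frequency in $x_1$ is $\eta_*+O(\theta^{-1/2})$. Such a packet keeps its width $\theta^{1/2}$ for a time $\theta$. We obtain
$$\int_{|t|\lesssim\theta}\int_{|x_1-2\eta_*t-r_0|\le\theta^{1/2}}n_f(t'+t,x_1)\,dx_1\,dt\lesssim\theta^{1/2}/\eta\qquad\text{for all }t',r_0 .$$
Since $\theta\gtrsim1/\mu$, each of $d_1,d_2,d$ is $\gtrsim\theta^{1/2}$ and $\lesssim\mu\theta$. Summing over strips in \eqref{k2} gives
\begin{equation}\label{A2}
A_\theta\lesssim\min(l,\theta^{-1/2})\,\frac{d+d_1d_2}{\theta\eta}\lesssim\min(l,\theta^{-1/2})(1+d_1)\frac\mu\eta\lesssim\frac{l\mu}\eta .
\end{equation}
By \eqref{lam}, $\lambda\mu/\eta\lesssim l$. Multiplying \eqref{A2} by the square of \eqref{A1}, we find
$$A_\theta^3\lessapprox m^2l\,\lambda\mu/\eta\lesssim(ml)^2 .$$
Thus $A_\theta\lessapprox\La^{-4\ga/3}$ by \eqref{ml}. The sums over $\theta$ and $\mu$ cost only logarithms.
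\end{proof}

\begin{proof}[Proof of Theorem \ref{first} and Proposition \ref{waves}]
Let $g$ be a free wave with $\|g(0)\|_2=1$ and $x$-frequency $\sim\eta$, where $\nu_1\lesssim\eta\lesssim\La^K$. We claim that, for every average $f$ of $u$,
\begin{equation}\label{2d}
\big\||f|_y|g|_y\big\|_{L^2_{t,x}}^2\lessapprox\La^{-\ga}.
\end{equation}
After splitting $g$ into a few sectors, we may assume $|\xi\cdot\omega|\sim\eta$ for some $\omega$. For $f'=P^x_{\le\mu_1}f$, Bernstein's inequality gives $|f'|_y^2\lesssim\mu_1n_{f'}$. By \eqref{plane}, $f'$ contributes $\mu_1/\eta\lesssim\La^{-\ga}$. By \eqref{s1}, $f-f'$ contributes $\lessapprox\E/\mu_1^2=\La^{-2\ga}$. This proves \eqref{2d}. By transference, \eqref{s1} and \eqref{2d} extend to $V_\Delta$.

Now let $w=U(t)w_0$ with $\|w_0\|_2=1$, and put $Y(\eta)=\|P^x_\eta w\|_{V_\Delta}$. We claim that
\begin{equation}\label{L1}
Y(\eta)\lesssim1\qquad\text{for }\nu_1\lesssim\eta\lesssim\La^K .
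\end{equation}
By Proposition \ref{vs}(1), we must estimate $\int_I\langle\V w,P^x_\eta\varphi\rangle dt$ for atoms $\varphi$ of $V_\Delta$. By \eqref{V} and \eqref{s1}, the part $P^x_{>\eta/64}\V$ contributes at most
$$\|P^x_{>\eta/64}\V\|_{L^2_{t,x}}\|w\|_{L^\infty_tL^2}\|P^x_\eta\varphi\|_{L^2_tL^\infty_xL^2_y}\lessapprox(\E^{1/2}/\nu_1)^{1/2}=\La^{-\ga}.$$
The part $P^x_{\le\eta/64}\V$ sees only the $x$-frequencies $\sim\eta$ of $w$, and we apply \eqref{2d} to both $w$ and $\varphi$. Thus
$$Y(\eta)\lesssim1+\La^{-\ga/2}\max_{\eta/4\le\eta'\le4\eta}Y(\eta').$$
Since $Y\lesssim\La^{1/6}$ by Proposition \ref{vs}(4), a bounded number of iterations gives \eqref{L1}.

By \eqref{L1} and transference, the estimates \eqref{s1}, \eqref{2d} and Lemma \ref{free} pass from free waves to $P^x_\eta U(t)w_0$. A second use of transference extends them to $V_U$. They are invariant under translations of the wave, so they hold for averages. Summing over the $O(\log\La)$ values of $\eta$ proves Theorem \ref{first}.

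In the same way, \eqref{s1} and Proposition \ref{vs}(4) give \eqref{w1}. For \eqref{w2}, split $v$ at $x$-frequency $\nu_1$. For the upper part, \eqref{L1} and \eqref{s2} bound the square of the norm by $\La$. For the lower part, Proposition \ref{vs}(4) and \eqref{s2} bound it by $\La^{1/3}(\nu_1+\La^{1/2})\lesssim\La$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
By Minkowski's inequality and transference, which applies because of \eqref{crude}, we may assume that
$$v=Pw,\qquad P=P^x_{\le\nu},\qquad w=U(t)w_0,\qquad\|w_0\|_2=1,$$
after enlarging $\nu$ by a constant. Put $\V_0=P^x_{\le\nu/100}\V$ and $\V_1=\V-\V_0$. Then
$$\cL v=\V_0v+G,\qquad G=[P,\V_0]w+P(\V_1w).$$
Let $Y=\||v|_y^2\|_{L^2_tH^{1/2}_x}^2$, which is finite.

\smallskip
\emph{Step 1: the functional.} Let $\kappa(h)=\nu\kappa_1(\nu h)$, where $\kappa_1\sim\langle h\rangle^{-2}$ has Fourier support in $[-10^{-3},10^{-3}]$. Such a function is obtained by convolving $\langle h\rangle^{-2}$ with a suitable nonnegative Schwartz function. Let $g$ be either $v$ or a translate of $u$. We apply \eqref{pv} to
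$$\int\kappa(h)\,M\big(g,v(\cdot-h\omega)\big)\,dh .$$
This functional is $O(\nu)$ by \eqref{mom}.

As functions of $h$, both $v(\cdot-h\omega)$ and $\partial_r(g\otimes\bar v(\cdot-h\omega))$ have frequency at most $2\nu$. By the local form of Bernstein's inequality, the squares of their norms at $h=0$ are bounded by the averages of these squares against $\kappa$. So the positive terms in \eqref{pv} control $D_\omega(g,v)$. If $g$ is a translate of $u$, they also control $\int_I\int q_gn_v$.

By \eqref{cons}, the remaining terms are constant multiples of
\begin{equation}\label{errs}
\int_I\int_{\R^2}a_0\,\partial_r\V_0\,|v|_y^2\,dx\,dt\qquad\text{and}\qquad\re\int_I\langle G,Av\rangle\,dt,\qquad A=2a_0\partial_r+\partial_ra_0+ib_0 .
\end{equation}
Here $a_0(t,r)$ and $b_0(t,r)$ are, up to signs, the convolutions of $\sgn*\kappa$ with $n_g$ and $j_g$, and $\partial_ra_0$ acts by multiplication. Both functions have frequency at most $\nu/1000$. By \eqref{mom},
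$$\|a_0\|_\infty+\|\partial_ra_0\|_{L^1_r}\lesssim1,\qquad\|\partial_ra_0\|_\infty+\|b_0\|_\infty\lesssim\nu .$$

\smallskip
\emph{Step 2: the force term.} The characteristic function of a half plane is a bounded multiplier on $H^\sigma(\R^2)$ for $0\le\sigma<\frac12$ \cite{St}. The function $a_0$ is a superposition of such functions and a constant, so it is a bounded multiplier too. Take $\sigma$ close to $\frac12$. By \eqref{V}, the first term in \eqref{errs} is bounded by
$$\|\nabla\V_0\|_{L^2_tH^{-\sigma}}Y^{1/2}\lesssim\nu^{\frac12-\sigma}\E^{1/4}Y^{1/2}\lesssim\La^{-\ga/2}(\nu Y)^{1/2}.$$

\smallskip
\emph{Step 3: the error $G$.} The commutator $[P,\V_0]$ involves only $x$-frequencies $\sim\nu$, and $A$ shifts frequencies by at most $\nu/1000$. So in $\langle[P,\V_0]w,Av\rangle$ both $w$ and $v$ may be replaced by waves of $x$-frequency $\sim\nu$. By \eqref{b1}, this term is $\lessapprox\nu\La^{-\ga}$.

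In $\langle\V_1w,PAv\rangle$, split $w$ and $v$ by means of $P^x_{\le\nu/1000}$. The term with two low parts vanishes, because $\V_1$ has frequency at least $\nu/100$. Suppose that $v$ or $w$ is replaced by a piece with $x$-frequency between $\nu/1000$ and $2\La$. Place that piece in $L^2_tL^\infty_xL^2_y$ by \eqref{b1}, the other function in $L^\infty_tL^2$, and $\V_1$ in $L^2_{t,x}$. The result is
$$\lessapprox\nu(\E^{1/2}/\nu)^{1/2}\lesssim\nu\La^{-\ga}.$$
The remaining piece $P^x_{>\La}w$ meets only the frequencies $\gtrsim\La$ of $\V$. We place $v$ in $L^2_tL^\infty_xL^2_y$ by \eqref{w1}, and obtain $\lessapprox\nu\La^{-1/4}\La^{1/6}$.

\smallskip
\emph{Step 4: conclusion.} Taking $g=v$ and using \eqref{radon}, we get $Y\lesssim\nu+\La^{-\ga/2}(\nu Y)^{1/2}$. Hence $Y\lesssim\nu$. Taking for $g$ any translate of $u$, we then get
$$D_\omega(g,v)+\int_I\int q_gn_v\,dr\,dt\lesssim\nu .$$
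By Minkowski's inequality this holds with $f$ in place of $g$. Bernstein's inequality for $v$ in the direction $\omega^\perp$ gives $|v|_y^2\lesssim\nu\,n_v$, and \eqref{b3} follows.

Apply the same inequality to $\partial_r(f\otimes\bar v)$, in the $\omega^\perp$ variable of $v$, for $\omega=e_1,e_2$. This gives
$$\int_I\int_{\R^2}\int_{\T^2}\big|\nabla_x\big(f(t,x,y)\overline{v(t,x,y')}\big)\big|^2\,dy\,dy'\,dx\,dt\lesssim\nu^2 .$$
If $f$ has $x$-frequency $\sim\eta\gg\nu$, so does the product. This proves \eqref{b4}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{nonres}]
Call the two averages $f,g$ and the two waves $v,v'$. We write $fg$ for $f_1\bar f_2$ in case (1), and for $f_1f_3$ in case (2). Put $l=L_1$ in case (1), $l=\La$ in case (2), and $\lambda=l\La$. In both cases $L_1L_2\gtrsim\lambda$, and only the frequencies $|k|\lesssim l$ of $fg$ contribute.

We may replace $m$ by $m'=m\prod_{j\le3}\phi(\xi_j/\eta)$. The resonance function is
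$$\Omega=|\zeta_1|^2-|\zeta_2|^2+|\zeta_3|^2-|\zeta_4|^2=-2ab-2(\xi_1-\xi_2)\cdot(\xi_3-\xi_2).$$
On the support of $m'$ we have $|\Omega|\sim L_1L_2$. So both $\sigma=m'$ and $\sigma=L_1L_2m'/\Omega$ are smooth bumps in the variables $a/L_1$, $b/L_2$, $\xi_j/\eta$, with uniform bounds. By Fourier inversion, $\Q_\sigma$ is a superposition of forms in which the four entries are translated, with total weight $O(1)$. Applying Bernstein's inequality in $y$ to $fg$, we get
\begin{equation}\label{Qs}
|\Q_\sigma|\lesssim\int_{\R^2}\min\big(l\|fg\|_{L^1_y},\ l^{1/2}|fg|_y\big)\,|v|_y|v'|_y\,dx,
\end{equation}
where an average over such translations is understood. All estimates below are uniform in them.

Write $v$ as an average of $P^x_{\le C\nu}w$ with $\|w\|_{V_U}\le1$. Let $v^\lambda$ be the same average of $P^x_{\le C\nu}w^\lambda$, with $w^\lambda$ from Proposition \ref{vs}(3). Do the same for $v'$. By \eqref{Qs} and \eqref{b3}, replacing $v$ and $v'$ by $v^\lambda$ and $v'^\lambda$ costs
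$$\lessapprox l^{1/2}\lambda^{-1/2}\nu=\nu\La^{-1/2}.$$

Next we show that
\begin{equation}\label{Lv}
\|\cL v^\lambda\|_{L^2_{t,z}}\lessapprox\lambda^{1/2}.
\end{equation}
By Proposition \ref{vs}(3), it suffices to bound $P^x_{\le C\nu}(\V w^\lambda)$ by $\nu$, up to $\La^\epsilon$. For the part $P^x_{\le10C\nu}w^\lambda$ this follows from \eqref{b3}, because $\V^2\lesssim\int|u|^4dy$. The other part meets only the frequencies $\gtrsim\nu$ of $\V$, which have $L^2_{t,x}$ norm $O(1)$ by \eqref{V}. We then use Bernstein's inequality from $L^1_x$ to $L^2_x$. This proves \eqref{Lv}.

We now drop the superscript $\lambda$ and integrate over $I$ the identity
$$\frac d{dt}\Q_{m'/\Omega}=-i\Q_{m'}+i\sum_{j=1}^4(-1)^j\,\Q_{m'/\Omega}(\dots,\cL f_j,\dots).$$
Each form $\Q_{m'/\Omega}$ is bounded by $\lambda^{-1}$ times the right side of \eqref{Qs}.

The boundary terms are $O(\nu^2/\La)$, since $|v|_y,|v'|_y\lesssim\nu$ and $f,g$ are bounded in $L^2$. The function $\cL f$ is an average of $F(u)$. So $\|(\cL f)g\|_{L^1_y}$ is bounded by an average of translates of $\int|u|^4dy$. By \eqref{b3}, the terms containing $\cL f$ or $\cL g$ are $\lessapprox\nu^2/\La$. By \eqref{Lv} and \eqref{b3}, the terms containing $\cL v$ or $\cL v'$ are
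$$\lessapprox\lambda^{-1}l^{1/2}\lambda^{1/2}\nu=\nu\La^{-1/2}.$$
Since $\nu\le\La^{1/2}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{third}]
We have $\|fv\|_{L^2_{t,z}}^2=\int_I\Q_1(f,f,v,v)\,dt$, and $|b|\gtrsim\La$ in this form. Let $L_0$ be a dyadic number which is a large multiple of $1+\eta^2/\La$. By Bernstein's inequality in $y$ and \eqref{b4}, the part with symbol $\phi(a/L_0)$ is bounded by
$$L_0\big\||f|_y|v|_y\big\|_{L^2_{t,x}}^2\lessapprox\frac{\nu_1^2}{\eta^2}+\frac{\nu_1^2}\La\lesssim\La^{-2\ga}.$$
The rest is a sum of $O(\log^2\La)$ forms with symbols $\psi_{L_1}(a)\psi_{L_2}(b)$, where $L_2\gtrsim\La$ and $L_1L_2\gg\eta^2$. By Lemma \ref{nonres}(1), each of them is $\lessapprox\nu_1\La^{-1/2}=\La^{-2\ga}$.
\end{proof}

\section{Energy increment and the completion of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{inc}]
We may take $t=T$. Let $P=P_{\le N}$, $w=Pu$ and $G=F(w)-PF(u)$. Since $\partial_tw=i(\Delta w-PF(u))$ and $\re\langle G,iG\rangle=0$,
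$$\frac d{dt}E(w)=\re\langle G,\partial_tw\rangle=\re\langle G,i\Delta w\rangle-\re\langle G,iF(w)\rangle .$$
By \eqref{X}, $P_\La u$ is a wave of size $O(\La^{-s})$ for each $\La\gtrsim N$.

\smallskip
\emph{The quartic term.} We must bound the time integral of
$$\im\big(\langle F(w),\Delta w\rangle-\langle F(u),P\Delta w\rangle\big).$$
Write $F(f)=2[|f|^2]f+\cN(f,f,f)$ and $\Delta=\Delta_x+\partial_y^2$. Note that $N^{-2}\Delta_xP$ and $N^{-2}\partial_y^2P$ are averaging operators.

Consider first the terms with $\cN$. Decompose the four factors $u$ dyadically. If all four dyadic parameters are at most $N/2$, then $P$ acts as the identity and the two expressions cancel. Otherwise, let $\La\ge N$ be the largest parameter, and move that factor to the last place. By Proposition \ref{quad}, these terms contribute $\lessapprox N^2\La^{-2s-\ga}$. The sum over $\La$ is $O(N^{2-2s-\ga/2})$.

Consider next the terms with $2[|f|^2]f$ and $\Delta_x$, decomposed in the same way. If one factor has $x$-frequency $\gtrsim\nu_2$, the last assertion of Proposition \ref{quad} gives the same bound. Otherwise, the factor of largest frequency has $|k|\sim\La$. It is paired in a $y$ integral with another factor, which must also have $|k|\sim\La$. Place these two in $L^2_tL^\infty_xL^2_y$ by \eqref{w1}, and the other two in $L^\infty_tL^2$. The operator $\Delta_x$ costs $\min(N^2,\nu_2^2)\le(N\La)^{2/3}$. The result is $\lessapprox N^{2/3}\La^{1-2s}$, whose sum over $\La$ is $O(N^{2-2s-1/4})$.

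Consider finally the terms with $2[|f|^2]f$ and $\partial_y^2$. The one containing only $w$ is real. The other is, up to sign,
$$\im\big\langle\V g,(P^x_{\le N})^2g\big\rangle,\qquad g=\partial_yP^y_{\le N}u .$$
If both copies of $g$ are replaced by $P^x_{\le N/2}g$, the inner product is real. Every other term contains a factor $P^x_\La g$ with $\La\ge N$. This factor has frequency in $[\La/2,2\La]$ and $x$-frequency $\sim\La$, and it is a sum of $O(1)$ waves of size $O(N\La^{-s})$. Proposition \ref{quad} again gives $\lessapprox N^2\La^{-2s-\ga}$.

\smallskip
\emph{The sextic term.} We must bound the time integral of
$$\langle F(w),F(w)\rangle-\langle F(u),PF(w)\rangle .$$
Split each of the six factors $u$ into a low part $P_{\le N/128}u$ and a high part. If at most one factor is high, then all six have frequency less than $N/6$. In that case $P$ acts as the identity wherever it occurs, and the two expressions cancel.

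In every other term, place two high factors in $L^2_tL^\infty$, choosing factors of $F(u)$ whenever possible. By \eqref{w2}, these two contribute $N^{1-2s+\epsilon}$. Usually the four remaining factors are averages of $w$, and they contribute $\|w\|_{L^\infty_tL^4}^4\lesssim N^{2-2s}$. The only exception occurs when all three factors of $F(u)$ are high. Then the remaining factors contribute
$$\|P_{>N/128}u\|_2\|w\|_6^3\lesssim N^{-s}N^{3-3s}\le N^{2-2s}.$$
So the sextic term is $O(N^{2-2s-8\ga+\epsilon})$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $u_0\in H^\infty$. By Bernstein's inequality, $\|P_{\le N}u_0\|_4^4\lesssim N^{2-2s}\|u_0\|_{H^s}^4$. So there is $R$, depending only on $s$ and $\|u_0\|_{H^s}$, such that $\mathcal H_N(u_0)\le R-1$ for all $N$.

Let $N\ge N_0(s,R)$, and consider a time interval of length at most one on which $\mathcal H_N(u)\le R$. The first term of $\mathcal H_N$ is conserved. By Theorem \ref{inc}, the second changes by $O(N^{-\ga/2})$. By Theorem \ref{lts} and the unitarity of $U(t)$, so does the third. Moreover, $\mathcal H_N(u)\le R$ implies $\|u\|_{H^s}\lesssim N^{1-s}$, so Proposition \ref{lwp} continues the smooth solution as long as this bound holds.

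A continuity argument and time reversal now show that $u$ exists and satisfies $\mathcal H_N(u(t))\le R$ for $|t|\le cN^{\ga/2}$, with $c=c(s,R)>0$. Choosing $N\sim(1+|t|)^{2/\ga}$ gives
$$\|u(t)\|_{H^s}\le C\big(s,\|u_0\|_{H^s}\big)(1+|t|)^{2(1-s)/\ga},$$
which is the stated bound.

For general $u_0\in H^s$, approximate by smooth data. The bound is uniform along the approximation. By Proposition \ref{lwp}, the smooth solutions converge on every bounded time interval to a solution with data $u_0$, which obeys the same bound. Uniqueness and continuous dependence also follow from Proposition \ref{lwp}.
\end{proof}

\end{document}
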